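\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Step}[1]{\par\smallskip\noindent\textbf{Step #1.}}
\newtheorem{Def}{Definition}[section]
\newtheorem{Le}{Lemma}[section]
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Rem}{Remark}[section]

\title{Stochastic wave equation with elastic reflection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
{\renewcommand{\thefootnote}{}\footnotetext{AMS subject classifications. 60H15, 35L85, 60G60.\\
\emph{Key words and phrases}: stochastic wave equation, obstacle problem, reflection measure, Gibbs measure, time reversal, pathwise uniqueness.}}
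\tableofcontents

\section*{R\'esum\'e}
Une corde amortie, excit\'ee par un bruit blanc espace-temps, rebondit sur un obstacle plat. Pour presque toute donn\'ee initiale au sens de la mesure de Gibbs, nous construisons une solution forte globale \`a chocs \'elastiques. Elle est unique parmi les solutions \'elastiques h\"old\'eriennes dont les chocs ne s'accumulent pas trop vite. Elle est la limite des \'equations p\'enalis\'ees et pr\'eserve la mesure de Gibbs.

\section*{Abstract}
We study the damped wave equation on the line, driven by space-time white noise and reflected on a flat obstacle. There is no comparison principle, and solutions have infinite energy. For almost every initial condition under the Gibbs measure, we construct a global strong solution with elastic collisions. It is unique, path by path, among H\"older continuous elastic solutions whose collisions do not accumulate too fast. Penalized equations converge to it, the limit does not depend on the penalization, and the Gibbs measure is invariant. As in the work of Gouden\`ege on the Cahn-Hilliard equation, explicit invariant measures and a forward-backward martingale decomposition replace the maximum principle.

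\section*{Introduction and main results}
The height $u$ of a damped string in a heat bath, placed above a rigid wall, is modelled by
\begin{equation}\label{eq}
\partial_t^2u+\partial_tu=\partial_x^2u-m^2u+\eta+\sqrt2\,\xi,\qquad t\ge0,\ x\in\R,
\end{equation}
where $m>0$ and $\xi$ is a space-time white noise. Other positive values of the damping and of the noise intensity reduce to these by scaling. The reaction $\eta$ of the wall is a measure which acts only at contact:
\begin{equation}\label{contact}
u\ge0,\qquad\eta\ge0,\qquad\int u\,d\eta=0.
\end{equation}
These conditions do not say how the string bounces, so an impact law has to be added.

The unforced string with finite energy was studied by Amerio and Prouse \cite{AP} and by Schatzman \cite{S}, who proved existence and uniqueness of energy conserving solutions above a concave obstacle. For a flat obstacle, Bamberger and Schatzman \cite{BS} found an explicit formula and proved that penalization converges. An external force makes the problem harder. Even a single particle with a smooth forcing may have several elastic motions, because impacts can accumulate (see \cite{B}).

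With noise, the theory of reflected equations is parabolic. Nualart and Pardoux \cite{NP} solved the reflected heat equation by monotonicity. Zambotti \cite{Z} identified its invariant measure, and its contact set was studied in \cite{DMZ}; see \cite{LLZ,LiLiZ} for recent work. For the stochastic wave equation, Kim \cite{K} treated a unilateral condition at the boundary, and Lin and Mueller \cite{LM} asked whether a singular drift prevents the solution from reaching zero. We know of no existence or uniqueness theorem for an obstacle along the whole string with space-time white noise. This is the problem considered here.

Our starting point is the method of Gouden\`ege \cite{G}, who built on Debussche and Zambotti \cite{DZ} to solve a reflected Cahn-Hilliard equation with singular drift. The method needs no maximum principle. One penalizes, obtains compactness from the explicit invariant measures and the Lyons-Zheng decomposition \cite{LZ}, and concludes by pathwise uniqueness and the Gy\"ongy-Krylov lemma \cite{GK}. In \cite{G}, uniqueness comes from a contraction in $H^{-1}$. No such contraction is available for \eqref{eq}, and we use the invariant measure for this step too. Three ingredients are needed.

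First, we show that the Gibbs measure describes the string on every spacelike or characteristic path. For wave equations without obstacle, invariance of Gibbs measures goes back to \cite{F,MV}. Second, since the energy is infinite, we express elasticity through a functional of the path along characteristics, and we verify it by the Lyons-Zheng decomposition. This functional is an invariant of Pitman's transform \cite{P,BBO}, and the law is stated as a local expansion, in the spirit of Davie \cite{D}. Third, we prove that at resolution $\eps$ there are only $o(\log\log(1/\eps))$ successive layers of collisions. Each layer depends in a H\"older continuous way on the earlier ones, and this yields uniqueness.

The main result is Theorem \ref{main}. For almost every initial condition under the Gibbs measure, \eqref{eq}--\eqref{contact} has a global strong elastic solution. It is the limit in probability of the penalized solutions, and the Gibbs measure is invariant. Uniqueness holds path by path in the class of Definition \ref{def}, which includes a bound on the accumulation of collisions. We do not claim uniqueness without that bound, nor existence for every initial condition. Theorem \ref{mass} gives the mean of the reflection measure, which does not vanish.

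\section{Preliminaries}
\subsection{Notation}
We use characteristic coordinates $z=(a,b)$, with $t=a+b$ and $x=a-b$. Then
\[
\partial_t^2+\partial_t-\partial_x^2+m^2=(\partial_a+\tfrac12)(\partial_b+\tfrac12)-c,\qquad c:=\tfrac14-m^2,
\]
and $\sqrt2\,\xi$ becomes a standard white noise $W$ for the measure $da\,db$. Functions are identified with measures through $da\,db$. We set $|z|=\max(|a|,|b|)$, and write $z\le z'$ if $a\le a'$ and $b\le b'$. For an integer $T\ge1$, let
\[
O=[-T,T]^2,\qquad\Delta(z)=\{z'\le z:\ t(z')\ge0\},\qquad\Delta_T=\Delta((T,T))\subset O.
\]
A rectangle is a set $Q=[a_0,a_1]\times[b_0,b_1]$. Its area is $|Q|$, the length of its longest side is $d(Q)$, and for a function $h$,
\[
h(Q)=h(a_1,b_1)-h(a_0,b_1)-h(a_1,b_0)+h(a_0,b_0).
\]
A \emph{decreasing path} is a piecewise linear curve along which $a$ is nondecreasing and $b$ is nonincreasing. It is parametrized by $x$, so that $dx=|da|+|db|$. A \emph{crossing} is a decreasing path $\gamma$ from $(-T,T)$ to $(T,-T)$. It splits $O$ into a lower part $O^-_\gamma$ and an upper part $O^+_\gamma$. Every decreasing path in $O$ is part of a crossing.

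We always write $v=e^{t/2}u$ and $\zeta=e^{t/2}\eta$. With initial position $u_0$ and velocity $u_1$, the mild form of \eqref{eq} is
\begin{equation}\label{mild}
v(z)=w(z)+\zeta(\Delta(z))+N(\Delta(z)),\qquad N(A):=\int_Ae^{t/2}dW+c\int_Av,
\end{equation}
where $w=\frac12(u_0(x+t)+u_0(x-t))+\frac12\int_{x-t}^{x+t}(u_1+\frac12u_0)$. For continuous solutions $\zeta$ charges no horizontal or vertical line of the $(a,b)$ plane, and for every rectangle
\begin{equation}\label{rect}
v(Q)=\zeta(Q)+N(Q).
\end{equation}

Let $\mu_m$ be the law of the stationary Ornstein-Uhlenbeck process $dX=-mX\,dx+dB$. Let $R$ be the Euclidean norm of three independent copies of it, and let $\nu$ be the law of $R$. The \emph{Gibbs measure} is the law of $(u_0,u_1)$ when $u_0$ has law $\nu$ and $u_1$ is an independent standard white noise on $\R$. The process $R$ is positive, stationary, Markov and reversible. It is the Doob transform, by the function $y\mapsto y$, of $X$ killed at $0$. Thus, on $[-2T,2T]$,
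\begin{align}
d\nu&=Z^{-1}X(-2T)X(2T)\mathbf 1_{\{X>0\}}\,d\mu_m,\label{nu}\\
d\mu_m&=Z'\exp\Big(-\frac{2m-1}4\big(X(-2T)^2+X(2T)^2\big)+\frac c2\int X^2dx\Big)d\mu_{1/2},\label{mum}
\end{align}
with normalizing constants $Z,Z'$. For $0<h\le4T$ and $\lambda>0$ we have
\begin{equation}\label{bes}
\begin{gathered}
\PP(R(0)\le\lambda)\le C\lambda^3,\qquad\PP\big(R(h)\le\lambda\,\big|\,R(0)\big)\le C\big(\lambda/\sqrt h\big)^3,\\
\PP\Big(\inf_{[h,4T]}R\le\lambda\,\Big|\,R(0)\Big)\le C\lambda/\sqrt h.
\end{gathered}
\end{equation}
The first two bounds follow from the Gaussian density. For the third, write the three-dimensional process as a rescaled and time-changed Brownian motion. From a point $y$, Brownian motion hits the ball of radius $\lambda$ with probability at most $\lambda/|y|$, and $\E|y+B(h)|^{-1}\le Ch^{-1/2}$.

The constant $C$ may depend on $m$ and $T$ and may change from line to line. We write $C_\omega$ for a finite constant which also depends on the realization.

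\subsection{The linear equation}\label{linear}
Let $\W$ be a white noise on $\R^2$ under a probability $\PP_0$, and set
\[
U(z)=\int_{z'\le z}e^{-(t(z)-t(z'))/2}\,\W(dz').
\]
This continuous stationary field solves $(\partial_a+\frac12)(\partial_b+\frac12)U=\W$. Its covariance is
\[
e^{-(|a-a'|+|b-b'|)/2}=e^{-\max(|t-t'|,|x-x'|)/2}.
\]
Three facts follow from this formula.
\begin{itemize}
\item On any decreasing path $\gamma$, the restriction $U|_\gamma$ has law $\mu_{1/2}$.
\item On a segment of $\gamma$ where $t$ is constant, $\partial_tU$ is a standard white noise independent of $U|_\gamma$.
\item The law of $U$ is invariant under $z\mapsto-z$. Hence $\hat\W:=(\partial_a-\frac12)(\partial_b-\frac12)U$ is also a white noise.
\end{itemize}
The noise $\W$ in $O^+_\gamma$ is independent of $U$ in $O^-_\gamma$. Likewise $\hat\W$ in $O^-_\gamma$ is independent of $U$ in $O^+_\gamma$. Integrals against $\W$ are It\^o integrals for increasing $a$, and integrals against $\hat\W$ are It\^o integrals for decreasing $a$.

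\subsection{Lipschitz approximation}
A \emph{penalization} is a sequence of Lipschitz functions $g_n:\R\to[0,\infty)$ such that
\begin{equation}\label{pen}
g_n=0\text{ on }[0,\infty),\qquad G_n(y):=\int_y^0g_n\longrightarrow+\infty\quad\text{for all }y<0.
\end{equation}
An example is $g_n(y)=ny^-$. The penalized equation is \eqref{mild} with $\eta$ replaced by $\eta^n=g_n(u^n)$. Picard iteration gives a unique continuous solution $u^n$, which is adapted. On $[-2T,2T]$ we define the probability measure
\begin{equation}\label{nun}
d\nu^n=Z_n^{-1}X(-2T)^+X(2T)^+e^{-\int G_n(X)dx}\,d\mu_m=:p_n\,d\mu_{1/2}.
\end{equation}
Put $F_n(y)=G_n(y)-cy^2/2$ and $f_n(y)=-F_n'(y)=g_n(y)+cy$. By \eqref{mum}, $p_n$ is the product of $\exp(-\int F_n(X)dx)$ and a symmetric function of the two end values. For a crossing $\gamma$, let
\[
\Pi_\gamma=p_n(U|_\gamma)\exp\Big(\int_{O_\gamma^+}f_n(U)\,d\W-\frac12\int_{O_\gamma^+}f_n(U)^2\Big)\exp\Big(\int_{O_\gamma^-}f_n(U)\,d\hat\W-\frac12\int_{O_\gamma^-}f_n(U)^2\Big).
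\]

\begin{Le}\label{flip}
For any two crossings, $\Pi_\gamma=\Pi_{\gamma'}$ $\PP_0$-almost surely.
\end{Le}
\begin{proof}
Drop the index $n$. Let $\gamma_0$ be the crossing formed by the left and bottom sides of $O$. It suffices to prove
\begin{equation}\label{green}
\int_{O_\gamma^-}f(U)\,d\W-\int_{O_\gamma^-}f(U)\,d\hat\W=\int_{\gamma_0}F(U)\,dx-\int_\gamma F(U)\,dx.
\end{equation}
By uniform approximation of $f$, we may assume that $f'$ and $f''$ are bounded. Approximate $\gamma$ by staircases $\gamma_h$ of the grid $h\Z^2$, with $1/h$ an integer. For a cell below $\gamma_h$, denote the corner values by $U_{00},U_{10},U_{01},U_{11}$, and let $\theta=e^{-h/2}$. The quantities
\[
U_{11}-\theta(U_{10}+U_{01})+\theta^2U_{00}\qquad\text{and}\qquad U_{00}-\theta(U_{10}+U_{01})+\theta^2U_{11}
\]
are the integrals over the cell of a weight $1+O(h)$ against $\W$ and $\hat\W$ respectively. Their difference is $(1-\theta^2)(U_{11}-U_{00})$. The values $U_{10}$ and $U_{01}$ are nonanticipating for both noises: one for the filtration in $b$, the other for the filtration in $a$. By the It\^o isometry either of them can be used in both Riemann sums. So the left-hand side of \eqref{green} is the limit in $L^2$ of
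\[
(1-\theta^2)\sum_{\text{cells}}\tfrac12\big(f(U_{10})+f(U_{01})\big)(U_{11}-U_{00}).
\]
Split $U_{11}-U_{00}$ through $U_{10}$ in the first term, and through $U_{01}$ in the second. An interior edge from $z$ to $z'\ge z$ then contributes
\[
\tfrac12\big(f(U(z))+f(U(z'))\big)\big(U(z')-U(z)\big)=F(U(z))-F(U(z'))+O\big(|U(z')-U(z)|^3\big).
\]
There are $O(h^{-2})$ interior edges and $O(h^{-1})$ boundary edges, and $1-\theta^2\sim h$. Hence the remainders and the boundary edges contribute $O(h^{1/2})$ in $L^1$. The main terms telescope along rows and columns. They give Riemann sums for the right-hand side of \eqref{green}.
\end{proof}

We write $\PP^n=\Pi_\gamma\PP_0$ and $W^n=\W-f_n(U)\mathbf 1_O$. We also set $\QQ^n=\exp(\int_Of_n(U)d\W-\frac12\int_Of_n(U)^2)\PP_0$.

\begin{Prop}\label{equil}
The measure $\PP^n$ is a probability, and it has the following properties.
\begin{enumerate}
\item[i)] For every crossing $\gamma$, $U|_\gamma$ has law $\nu^n$. The law of $U$ on $O$ is invariant under $z\mapsto-z$.
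\item[ii)] $W^n$ is a white noise on $O$, and \eqref{rect} holds in $O$ for $(U,g_n(U),W^n)$. Moreover $d\PP^n/d\QQ^n=p_n(U|_{\gamma_0})$.
\item[iii)] Let $\{t_1\}\times J$ be a segment of $O$, in the coordinates $(t,x)$. On the triangle above this segment, $U$ solves the penalized Cauchy problem. The initial position, initial velocity and noise are independent. The position has law $\nu^n$ restricted to $J$, and the velocity is a standard white noise.
\end{enumerate}
\end{Prop}
\begin{proof}
Since $f_n$ has linear growth and $U$ is Gaussian, Novikov's criterion applies on short intervals of $a$. So the first exponential in $\Pi_\gamma$ has conditional mean one given $U$ on $O^-_\gamma$, and the second has conditional mean one given $U$ on $O^+_\gamma$. Integrating them in turn shows that $\PP^n$ is a probability and that $U|_\gamma$ has law $p_n\mu_{1/2}$. The map $z\mapsto-z$ exchanges $\Pi_{\gamma_0}$ and $\Pi_{-\gamma_0}$, which are equal. This proves i).

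Under $\QQ^n$, Girsanov's theorem shows that $W^n$ is a white noise whose restriction to $O$ is independent of $U|_{\gamma_0}$. This gives ii).

For iii), choose $\gamma$ containing the segment and condition on $U$ in $O^+_\gamma$. The second exponential disappears. The first one turns the linear equation above $\gamma$ into the penalized equation. The factor $p_n(U|_\gamma)$ changes the law of $U|_\gamma$ to $\nu^n$. By Section \ref{linear}, it does not affect the velocity or the noise.
\end{proof}

\section{Solutions of the equation with a reflection measure}
For a continuous function $h$ on $I=[b_0,b_1]$, set
\[
H_I(h)=h(b_0)+h(b_1)-2\min_Ih.
\]
An \emph{$\eps$-chain} is a sequence of points such that $z_{i+1}\ge z_i+(\eps,\eps)$ for all $i$. We denote by $K_u(\eps)$ the largest number of points in an $\eps$-chain of zeros of $u$, in the domain under consideration.

\begin{Def}\label{def}
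Fix a realization of $(u_0,u_1,W)$. A pair $(u,\eta)$ is a \emph{solution} on $\Delta_T$ if:
\begin{enumerate}
\item[(a)] $u$ is continuous and nonnegative, and $\eta$ is a finite positive measure;
\item[(b)] equation \eqref{mild} holds for all $z\in\Delta_T$;
\item[(c)] $\int u\,d\eta=0$.
\end{enumerate}
It is \emph{elastic} if:
\begin{enumerate}
\item[(d)] for all rectangles $Q=[a_0,a_1]\times I\subset\Delta_T$,
\[
\big|H_I(u(a_1,\cdot))-H_I(u(a_0,\cdot))\big|\le C_\omega\,d(Q)^{3/4}.
\]
\end{enumerate}
It is \emph{tame} if:
\begin{enumerate}
\item[(e)] $u$ is H\"older continuous with exponent $9/20$;
\item[(f)] $K_u(\eps)=o(\log\log(1/\eps))$ as $\eps\to0$.
\end{enumerate}
\end{Def}

\begin{Rem}
Condition (d) is a rough form of the energy conservation law of \cite{S}. If $u(a,\cdot)$ is smooth and monotone on $I$, then $H_I=\int_I|\partial_bu|$, and $|\partial_bu|$ is preserved by elastic collisions. For the unforced string, a collision with restitution coefficient $e$ changes $H_I$ by $(e-1)\Lambda_Q$, with $\Lambda_Q$ as in Lemma \ref{local}. For Brownian paths near a collision, this is of order $d(Q)^{1/2}$ unless $e=1$. The noise changes $H_I$ only by an amount of order $d(Q)$, up to logarithms.
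\end{Rem}

\subsection{Pathwise uniqueness}
This subsection is deterministic. We assume that $u_0>0$, that $w$ and $z\mapsto\int_{\Delta(z)}e^{t/2}dW$ are H\"older continuous with exponent $9/20$, and that
\[
\Big|\int_Qe^{t/2}dW\Big|\le C_\omega\,d(Q)^{3/4}\qquad\text{for all rectangles }Q\subset\Delta_T.
\]
For Gibbs initial data these assumptions hold almost surely; see \eqref{modulus} for the last one. We call $u$ \emph{sparse} if, for all dyadic $\rho\le1$, at most $C_\omega\rho^{-7/10}$ squares of the grid $\rho\Z^2$ meet $\{u\le\rho^{4/9}\}$.

\begin{Prop}\label{unique}
Let $(u,\eta)$ and $(u',\eta')$ be tame elastic solutions on $\Delta_T$ with the same data. If $u$ is sparse, then $(u,\eta)=(u',\eta')$.
\end{Prop}

We first show that the mass of a small rectangle is almost determined by the solution on its two incoming sides.

\begin{Le}\label{local}
For $Q=[a_0,a_1]\times I$ with $I=[b_0,b_1]$, let
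\[
\Lambda_Q(v)=\Big(v(a_0,b_0)-\min_{[a_0,a_1]}v(\cdot,b_0)-\min_Iv(a_0,\cdot)\Big)^+.
\]
Every elastic solution satisfies $|\zeta(Q)-2\Lambda_Q(v)|\le C_\omega d(Q)^{3/4}$ for all $Q\subset\Delta_T$.
\end{Le}
\begin{proof}
On $Q$, the function $v$ differs from a constant multiple of $u$ by at most $C_\omega d(Q)$. So (d) also holds for $v$. Let $Q_a=[a_0,a]\times I$ and $Y(a)=\min_Iv(a,\cdot)$. The definition of $H_I$ and \eqref{rect} give
\[
Y(a)=Y(a_0)+v(a,b_0)-v(a_0,b_0)+e(a)+\tfrac12\zeta(Q_a),
\]
where $2e(a)=N(Q_a)-H_I(v(a,\cdot))+H_I(v(a_0,\cdot))$. The function $e$ is continuous, vanishes at $a_0$, and is bounded by $C_\omega d(Q)^{3/4}$. Now $Y\ge0$, and by (c) the continuous function $a\mapsto\zeta(Q_a)$ increases only where $Y=0$. Skorokhod's lemma \cite[Lemma VI.2.1]{RY} yields
\[
\tfrac12\zeta(Q)=\sup_{a\in[a_0,a_1]}\big(v(a_0,b_0)-v(a,b_0)-Y(a_0)-e(a)\big)^+ .
\]
This differs from $\Lambda_Q(v)$ by at most $\sup|e|$.
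\end{proof}

\begin{proof}[Proof of Proposition \ref{unique}]
Let $\Phi(z)=\zeta(\Delta(z))$, with $\Phi=0$ for $t<0$, and define $\Phi'$ in the same way. By \eqref{mild} and (e), both are H\"older continuous with exponent $9/20$. Therefore a horizontal or vertical strip of width $\eps$ has mass at most $C_\omega\eps^{9/20}$ under $\zeta$ and $\zeta'$.

Since $u_0>0$, there is $t_0>0$ such that $u$ and $u'$ are positive on $D_0=\Delta_T\cap\{t\le t_0\}$. Let $\mathcal Z$ be the union of their zero sets. A set $D$ with $D_0\subset D\subset\Delta_T$ is called a \emph{lower set} if $\Delta(z)\subset D$ for all $z\in D$. For such a set put $\delta(D)=\sup_D|\Phi-\Phi'|$. Gronwall's lemma applied to \eqref{mild} gives
\begin{equation}\label{gron}
\sup_D|v-v'|\le C\delta(D).
\end{equation}
For $\eps<\min(1,t_0/2)$, define
\[
D^\eps=\{z\in\Delta_T:\ z'-(\eps,\eps)\in D\text{ for all }z'\in\mathcal Z\cap\Delta(z)\}.
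\]
This is a lower set containing $D$. It is obtained by crossing one more layer of collisions.

\Step{1} We prove that, with a constant independent of $D$ and $\eps$,
\begin{equation}\label{layer}
\delta(D^\eps)\le C_\omega\big(\delta(D)+\eps^{9/20}\big)^{1/21}.
\end{equation}
Write $\kappa=\delta(D)+\eps^{9/20}$. Since $\Phi$ and $\Phi'$ are bounded, we may assume that $\kappa$ is small. Take a dyadic $\rho$ with $\rho\le\kappa^{20/21}<2\rho$. In particular $\rho<t_0$.

Fix $z\in D^\eps\setminus D$. The set $\overline D\cap\Delta(z)$ is the region below the graph of a $1$-Lipschitz function $t=\Gamma(x)$, defined on the base of $\Delta(z)$. Along this graph $a$ is nondecreasing and $b$ is nonincreasing. Choose points $z_i=(a_i,b_i)$, $0\le i\le k$, on the graph, including its two ends, such that consecutive values of $x$ differ by a number in $[\rho/2,\rho]$. Then $k\le C/\rho$.

Let $Q_i=[a_{i-1},a_i]\times[b_i,b_{i-1}]$, with lower corner $z_i^-=(a_{i-1},b_i)$ and upper corner $z_i^+=(a_i,b_{i-1})$. Set
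\[
S^-=\bigcup_{i=0}^k\Delta(z_i),\qquad S^+=\bigcup_{i=1}^k\Delta(z_i^+).
\]
We have $S^-\subset\overline D\cap\Delta(z)\subset S^+\subset\Delta(z)$. Up to sets that neither measure charges, $S^+$ is the disjoint union of $S^-$ and the $Q_i$. We estimate three contributions to $\Phi(z)-\Phi'(z)$.

\emph{The set $S^-$.} Since $\zeta(S^-)=\sum_i\Phi(z_i)-\sum_i\Phi(z_i^-)$, we have
\[
|\zeta(S^-)-\zeta'(S^-)|\le C\kappa/\rho.
\]

\emph{The set $\Delta(z)\setminus S^+$.} Let $z'\in\mathcal Z$ belong to this set. As $z\in D^\eps$, we have $z'\le z_i^++(\eps,\eps)$ for some $i$, whereas $z'\le z_i^+$ fails. So $z'$ lies in one of $2k$ strips of width $\eps$. Both measures therefore give this set a mass at most $C_\omega\kappa/\rho$.

\emph{The rectangles $Q_i$.} Those contained in $\{t\le t_0\}$ carry no mass, and the others lie in $\Delta_T$. Suppose that $u>\rho^{4/9}$ on $Q_i$. Using \eqref{gron} at $z_i$ and (e), we obtain on $Q_i$
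\[
u'\ge\rho^{4/9}-C_\omega(\kappa+\rho^{9/20})>0,
\]
so again there is no mass. A square of the grid $\rho\Z^2$ meets a bounded number of the $Q_i$, because their ranges of $x$ are consecutive intervals of length at least $\rho/2$. By sparseness, at most $C_\omega\rho^{-7/10}$ rectangles remain. The bottom and left sides of each of them lie in $\overline D$. Lemma \ref{local} and \eqref{gron} give
\[
|\zeta(Q_i)-\zeta'(Q_i)|\le C_\omega(\kappa+\rho^{3/4}).
\]

Adding the three contributions, we get $|\Phi(z)-\Phi'(z)|\le C_\omega(\kappa/\rho+\rho^{1/20})\le C_\omega\kappa^{1/21}$. This proves \eqref{layer}.

\Step{2} Define $D_{j+1}=(D_j)^\eps$. If $z\notin D_{j+1}$, there is $z'\in\mathcal Z\cap\Delta(z)$ such that $z'-(\eps,\eps)\notin D_j$. By induction, $\Delta(z)$ contains an $\eps$-chain of $j+1$ points of $\mathcal Z$. The zeros of $u$ in this chain form an $\eps$-chain, and so do the zeros of $u'$. Hence $D_j=\Delta_T$ for
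\[
j=j(\eps):=K_u(\eps)+K_{u'}(\eps)+1.
\]
We have $\delta(D_0)=0$. By \eqref{layer}, the numbers $\kappa_j=\delta(D_j)+\eps^{9/20}$ satisfy $\kappa_{j+1}\le C_\omega\kappa_j^{1/21}$. It follows that
\[
\delta(\Delta_T)\le C_\omega\exp\Big(-\tfrac9{20}\,21^{-j(\eps)}\log(1/\eps)\Big).
\]
By (f), the right-hand side tends to $0$ with $\eps$. Thus $\Phi=\Phi'$, so $\eta=\eta'$, and \eqref{gron} gives $u=u'$.
\end{proof}

\subsection{Convergence of the invariant measures}
\begin{Le}\label{tv}
The measures $\nu^n$ converge to $\nu$ in total variation. There is $q>1$ such that $(p_n)$ is bounded in $L^q(\mu_{1/2})$. The laws of $U$ under $\PP^n$ are tight in $\mathcal C(O)$.
\end{Le}
\begin{proof}
If $X\ge0$, then $\int G_n(X)=0$. If $\min X<0$, this integral tends to infinity by \eqref{pen} and Fatou's lemma. Comparing \eqref{nu} and \eqref{nun}, we obtain the first claim by dominated convergence. We also obtain $Z_n\ge Z$, so that
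\begin{equation}\label{dom}
d\nu^n\le C|X(-2T)X(2T)|\,d\mu_m.
\end{equation}
By \eqref{mum}, $p_n\le Ce^{C\|X\|_\infty^2}$. Together with \eqref{dom} and Fernique's theorem, this bounds $\int p_n^{q-1}d\nu^n$ for $q$ close to $1$.

Finally, every horizontal or vertical segment of $O$ is part of a crossing. Proposition \ref{equil} i), \eqref{dom} and the Cauchy-Schwarz inequality give, for every $p\ge1$,
\[
\E^n|U(z)|^p\le C_p,\qquad\E^n|U(z)-U(z')|^p\le C_p|z-z'|^{p/2}.
\]
Tightness follows from Kolmogorov's criterion.
\end{proof}

\subsection{Existence of stationary solutions}
We identify a white noise on $O$ with the continuous field of its integrals of $e^{t/2}$ over the rectangles with lower corner $(-T,-T)$. By \eqref{rect}, the distribution function of $e^{t/2}g_n(U)$ is a continuous function of $(U,W^n)$, and this function does not depend on $n$. Hence the laws of $(U,g_n(U),W^n)$ under $\PP^n$ are tight, the measures being endowed with weak convergence. We call any limit in law of a subsequence an \emph{equilibrium limit}.

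\begin{Th}\label{stat}
Let $(u,\eta,W)$ be an equilibrium limit.
\begin{enumerate}
\item[i)] On every crossing, $u$ has law $\nu$. The field $W$ is a white noise. Almost surely, \eqref{contact} and \eqref{rect} hold on $O$.
\item[ii)] Almost surely, $u$ is sparse and satisfies (d), (e) and (f) on $O$.
\end{enumerate}
\end{Th}
\begin{proof}
By Skorokhod's representation theorem we may assume that the convergence is almost sure. The laws are identified by Proposition \ref{equil} and Lemma \ref{tv}. In particular $u\ge0$. Identity \eqref{rect} passes to the limit. The measure $g_n(U)$ is carried by $\{U\le0\}$ and $U$ converges uniformly, so $\eta$ is carried by $\{u=0\}$. This proves i).

Part ii) is proved in Section \ref{sec3}, in Lemma \ref{sparse} and Propositions \ref{chains} and \ref{elastic}. These results do not use Theorem \ref{main}.
\end{proof}

\subsection{Existence of strong solutions}
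\begin{Th}\label{main}
Let $m>0$. Let $(u_0,u_1)$ be distributed according to the Gibbs measure, and let $W$ be an independent white noise. There is a random pair $(u,\eta)$ on $\{t\ge0\}$ with the following properties.
\begin{enumerate}
\item[i)] Almost surely, for every $T$, it is a tame elastic solution on $\Delta_T$, and it is the only one.
\item[ii)] For every penalization, $u^n\to u$ locally uniformly and $\eta^n\to\eta$ vaguely, in probability. In particular $(u,\eta)$ is adapted to the completed filtration generated by the initial data and the noise.
\item[iii)] For every $t_1\ge0$, the field $u(t_1+\cdot,\cdot)$, in the coordinates $(t,x)$, has the same law as $u$. Thus the Gibbs measure is invariant. Along any decreasing path in $\{t\ge0\}$, $u$ has the law of $R$.
\end{enumerate}
\end{Th}
By Fubini's theorem, a strong solution satisfying i) exists for almost every deterministic initial condition.

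\begin{proof}
\Step{1} Fix $T$. Apply Proposition \ref{equil} iii) to the segment $\{0\}\times[-2T,2T]$. By Lemma \ref{tv}, the law of $(w,W,u^n,\eta^n)$ on $\Delta_T$ is at total variation distance $o(1)$ from the corresponding law under $\PP^n$. So these laws are tight.

In any limit, \eqref{mild} holds, and $(u,\eta,W)$ has the law of the restriction to $\Delta_T$ of an equilibrium limit. Here the base of $\Delta_T$ carries no mass, since $u$ is positive on it. By Theorem \ref{stat}, the limit is almost surely a sparse, tame and elastic solution.

\Step{2} We recall the lemma of Gy\"ongy and Krylov \cite[Lemma 1.1]{GK}. A sequence of random elements of a Polish space converges in probability if every pair of subsequences has a further joint subsequence which converges in law to a measure carried by the diagonal.

Take two subsequences $(n_k)$ and $(n_k')$. Along a further subsequence, $(w,W,u^{n_k},\eta^{n_k},u^{n_k'},\eta^{n_k'})$ converges in law. By Step 1, the limit consists of two sparse, tame and elastic solutions with the same data. They are equal by Proposition \ref{unique}. Hence $(u^n,\eta^n)$ converges in probability on $\Delta_T$.

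The limits for different $T$ are consistent. They are sparse, tame and elastic, so Proposition \ref{unique} gives i). It also shows that the limit does not depend on the penalization. This proves ii).

\Step{3} Let $J$ be a bounded interval, and take $T$ so large that $\{t_1\}\times J\subset O$. Consider $U$ under $\PP^n$, on the triangle above this segment. By Steps 1 and 2, it converges in law to $u$ on that triangle. By Proposition \ref{equil} iii), Lemma \ref{tv} and ii), its translate converges in law to $u$ on the triangle above $\{0\}\times J$. As $J$ is arbitrary, $u$ is stationary in time. The initial velocity is the right derivative of $u$ at $t=0$ in the sense of distributions in $x$, so the law of position and velocity is invariant. The last assertion follows from Theorem \ref{stat} i).
\end{proof}

\begin{Rem}
For $m=1/2$ we have $c=0$. In the variables $s_1=e^a$, $s_2=e^b$, the field $v$ then solves the undamped equation $\partial_{s_1}\partial_{s_2}v=\dot W+\zeta$ on $\{s_1s_2\ge1\}$, with a standard white noise $\dot W$. It is an elastically reflected Brownian sheet. On every decreasing path it has the law of the norm of a Brownian sheet with values in $\R^3$.
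\end{Rem}

\section{Contact set and reflection measure}\label{sec3}
In this section $(u,\eta,W)$ is an equilibrium limit on $O$. We use part i) of Theorem \ref{stat} and prove part ii).

\subsection{Size of the contact set}
Along horizontal and vertical lines, the increments of $u$ are bounded in law by those of a three-dimensional Ornstein-Uhlenbeck process. They have Gaussian tails, and the usual chaining argument gives the first of the two bounds
\begin{equation}\label{modulus}
\sup_{|z-z'|\le h}|u(z)-u(z')|\le C_\omega\sqrt{h\log(2+1/h)},\qquad|N(Q)|\le C_\omega\sqrt{|Q|\log(2+1/|Q|)}.
\end{equation}
The second bound holds simultaneously for all rectangles in $O$. Indeed, $\int_Qe^{t/2}dW$ is a rectangular increment of a Brownian sheet in the variables $(e^a,e^b)$, and this is the modulus of continuity of Orey and Pruitt \cite{OP}. The term $c\int_Qv$ is smaller. By \eqref{rect}, a strip of width $h$ has $\eta$-mass at most $C_\omega h^{9/20}$.

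\begin{Le}\label{sparse}
Almost surely, $u$ satisfies (e) and is sparse. Moreover, fix $I=[b_0,b_1]$ with $b_0<b_1$, and let $Y(a)=\min_Iu(a,\cdot)$. Then, almost surely, $\{Y=0\}$ has Lebesgue measure zero and
\begin{equation}\label{double}
\eta\big(\{(a,b):\ b\notin(b_0,b_1),\ Y(a)=0\}\big)=0.
\end{equation}
\end{Le}
\begin{proof}
Property (e) follows from \eqref{modulus}. For small $\rho$, a grid square which meets $\{u\le\rho^{4/9}\}$ has a corner where $u\le2\rho^{4/9}$. By \eqref{bes}, the expected number of such corners is at most $C\rho^{-2/3}$. Markov's inequality and the Borel-Cantelli lemma give sparseness. For fixed $a$ we have $Y(a)>0$ almost surely, so $\{Y=0\}$ is Lebesgue negligible.

Since $\eta$ charges no horizontal line, it suffices to prove \eqref{double} with $b$ restricted to an interval $J$ at distance $r>0$ from $I$. Suppose that $u(a,\cdot)$ vanishes somewhere in $I$ and somewhere in $J$, for some $a\in[j\rho,(j+1)\rho]$. For small $\rho$, the minima of $u(j\rho,\cdot)$ on $I$ and on $J$ are then both at most $\rho^{4/9}$. By \eqref{bes}, stationarity and the strong Markov property of $R$, this has probability at most $C_r\rho^{8/9}$. The expected number of such $j$ is at most $C_r\rho^{-1/9}$, and each corresponding strip has mass at most $C_\omega\rho^{9/20}$. Their total mass tends to $0$ in probability.
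\end{proof}

\subsection{Chains of collisions}
\begin{Prop}\label{chains}
Almost surely, $K_u(\eps)\le C_\omega(\log\log\log(1/\eps))^{24}$ for small $\eps$. In particular (f) holds.
\end{Prop}
\begin{proof}
Let $\ell=\log(1/\eps)$ and $r=\ell^{-24}$. We show that an $\eps$-chain of three zeros is unlikely to fit in a strip of width $r$, and then we iterate. By \eqref{modulus}, almost surely for all small $\eps$,
\begin{equation}\label{good}
\sup_{|z-z'|\le h}|u(z)-u(z')|\le\ell\sqrt h\ \text{ for }h\ge\eps^3,\qquad|N(Q)|\le\ell\sqrt{|Q|}\ \text{ for }|Q|\ge\eps^2.
\end{equation}

\Step{1} Assume \eqref{good}. Let $z_i=(a_i,b_i)$, $i=1,2,3$, be an $\eps$-chain of zeros with $b_3-b_1\le r$. Write $z_{i+1}-z_i=(\alpha_i,\beta_i)$. Suppose first that $\alpha_1\beta_1\le\alpha_2\beta_2$.

Apply \eqref{rect} to the rectangle with opposite corners $z_i$ and $z_{i+1}$. As $\zeta\ge0$, we get
\[
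v(a_i,b_{i+1})+v(a_{i+1},b_i)\le\ell\sqrt{\alpha_i\beta_i},\qquad i=1,2.
\]
The same identity on $[a_2,a_3]\times[b_1,b_2]$ gives
\[
v(a_3,b_1)\le v(a_3,b_2)+v(a_2,b_1)+\ell\sqrt{\alpha_2\beta_1}\le3\ell\sqrt{\alpha_2r}.
\]
Thus $u$ is small at the four points $(a_1,b_2)$, $z_1$, $(a_2,b_1)$, $(a_3,b_1)$, which lie on one decreasing path.

Choose dyadic numbers $A,B,A'$ with $\alpha_1\in[A,2A)$, $\beta_1\in[B,2B)$ and $\alpha_2\in[A',2A')$. Note that $AB\le2A'r$. Choose a dyadic $h\in[AB/(32T),AB/(16T)]$. For small $\eps$ we have $\eps^3\le h\le\min(A,B,A')/8$. Round $z_1$ to a point $(\bar a,\bar b)\in h\Z^2\cap O$, and round $a_2$ to $a'\in h\Z\cap[-T,T]$. With $\lambda=C\ell\sqrt{AB}$ and $\lambda'=C\ell\sqrt{A'r}$, we obtain $a'-\bar a\in[A/2,3A]$ and
\begin{equation}\label{event}
u(\bar a,\bar b)\le\lambda,\qquad\inf_{b\ge\bar b+B/2}u(\bar a,b)\le\lambda,\qquad u(a',\bar b)\le\lambda,\qquad\inf_{a\ge a'+A'/2}u(a,\bar b)\le\lambda'.
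\end{equation}

\Step{2} Consider the path which goes down to $(\bar a,\bar b)$ and then to the right. On it, $u$ has the law of the reversible Markov process $R$. By \eqref{bes}, the event \eqref{event} has probability at most
\[
C\lambda^3\cdot\frac{\lambda}{\sqrt B}\cdot\Big(\frac{\lambda}{\sqrt A}\Big)^3\cdot\frac{\lambda'}{\sqrt{A'}}.
\]
There are at most $Ch^{-2}$ choices of $(\bar a,\bar b)$, and at most $CA/h$ choices of $a'$. For given $A,B,A'$, the total is at most
\[
Ch^{-3}\lambda^7(AB)^{-1/2}\,\ell\sqrt r\le C\ell^8\sqrt r.
\]
There are at most $C\ell^3$ choices of $(A,B,A')$. So the union of all the events \eqref{event} has probability at most $C\ell^{11}\sqrt r=C/\ell$.

If $\alpha_1\beta_1>\alpha_2\beta_2$, apply the same argument after the reflection $z\mapsto-z$. It uses \eqref{rect} on $[a_1,a_2]\times[b_2,b_3]$, and the path which goes right to $z_3$ and then down. If $a_3-a_1\le r$ instead of $b_3-b_1\le r$, exchange the two coordinates.

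\Step{3} Apply the Borel-Cantelli lemma along $\eps_j=\exp(-2^j)$. Almost surely, for large $j$, the first and third points of every $\eps_j$-chain of three zeros differ by more than $2^{-24j}$ in both coordinates. Keeping every other point of a chain, we get $K_u(\eps_j)\le2K_u(2^{-24j})$. Since $K_u$ is nonincreasing,
\[
K_u(\eps)\le2K_u\big((2\log(1/\eps))^{-24}\big)\qquad\text{for all small }\eps.
\]
Use this inequality three times, and then the trivial bound $K_u(r)\le1+2T/r$.
\end{proof}

\subsection{The elastic law}
\begin{Prop}\label{elastic}
Almost surely, $u$ satisfies (d) for all rectangles in $O$.
\end{Prop}
\begin{proof}
Fix a nondegenerate rectangle $Q=[a_0,a_1]\times I$, with $I=[b_0,b_1]$. We write $U_a=U(a,\cdot)$ and $\eta^n=g_n(U)$.

\Step{1} We derive a forward-backward decomposition. Under $\PP_0$,
\[
dU_a=-\tfrac12U_a\,da+dM_a,\qquad M_a(b)=\int_{[-T,a]\times(-\infty,b]}e^{-(b-b')/2}\,\W(da',db').
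\]
The process $M$ is a Brownian motion in $a$, with spatial covariance $e^{-|b-b'|/2}$. The same equation holds for decreasing $a$, with a Brownian motion $\hat M$ built from $\hat\W$ on $b'\ge b$.

Let $\Psi(h)$ be a smooth function, with bounded gradient, of finitely many values of $h$ on $I$. We view $D\Psi$ as a signed measure on $I$. Apply It\^o's formula in both directions and subtract. The drift $-\frac12U_a$ and the second order terms cancel. Now write $\W=W^n+f_n(U)\mathbf 1_O$, and split $\hat\W$ in the same way. Since $\PP^n\ll\PP_0$, we get $\PP^n$-almost surely
\begin{equation}\label{LZ}
2\big(\Psi(U_{a_1})-\Psi(U_{a_0})\big)=\NN-\hat\NN+\int_{a_0}^{a_1}\!\!\int_{-T}^TD\Psi(U_a)\big[k(\cdot,b')\big]\,f_n(U(a,b'))\,db'\,da,
\end{equation}
where $k(b,b')=\operatorname{sign}(b-b')e^{-|b-b'|/2}$. Here $\NN$ is the integral of $D\Psi(U_a)$ against the analogue of $M$ built from $W^n$. It is the terminal value of a continuous martingale under $\QQ^n$. The term $\hat\NN$ is its counterpart for the reflected field.

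By Proposition \ref{equil} ii) and Lemma \ref{tv}, $d\PP^n/d\QQ^n$ is bounded in $L^q(\QQ^n)$. H\"older's inequality and the exponential martingale inequality give, for any continuous $\QQ^n$-martingale started from $0$,
\begin{equation}\label{tail}
\PP^n\big(|\NN|>\lambda,\ \langle\NN\rangle\le\sigma\big)\le Ce^{-\lambda^2/(C\sigma)}.
\end{equation}
By Proposition \ref{equil} i), the same bound holds for backward martingales.

\Step{2} We choose $\Psi$. Let $Y^n(a)=\min_IU_a$ and $\delta>0$. For a finite set $J\subset I$ and $\beta>0$, put
\[
S(h)=-\beta^{-1}\log\sum_{b\in J}e^{-\beta h(b)}.
\]
Its gradient is a probability measure $\pi$ on $J$. By tightness we can choose $J$, and then $\beta$, such that the event
\[
\Omega_\delta=\Big\{\sup_a|S(U_a)-Y^n(a)|\le\delta\Big\}
\]
has $\PP^n$-probability at least $1-\delta$ for every $n$. Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,\delta]$, $0\le\chi'\le1$, and $\chi'=1$ on $[2\delta,\infty)$. Set
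\[
\Psi(h)=h(b_0)+h(b_1)-2\chi(S(h)).
\]
On $\Omega_\delta$ we have $|\Psi(U_a)-H_I(U_a)|\le6\delta+2Y^n(a)^-$. Moreover,
\begin{equation}\label{split}
D\Psi=\big(\delta_{b_0}+\delta_{b_1}-2\pi\big)+2\big(1-\chi'(S)\big)\pi.
\end{equation}
On $\Omega_\delta$, the second term vanishes unless $Y^n(a)\le3\delta$. Define
\[
\sigma_n=\operatorname{Leb}\{a\in[-T,T]:Y^n(a)\le3\delta\},\qquad\kappa_n=\eta^n\big(\{(a,b'):b'\notin(b_0,b_1),\ Y^n(a)\le3\delta\}\big).
\]

We bound the last term of \eqref{LZ} on $\Omega_\delta$, recalling that $f_n(U)=g_n(U)+cU$.
\begin{itemize}
\item Suppose $b'\in(b_0,b_1)$ and $g_n(U(a,b'))\ne0$. Then $Y^n(a)\le0$, so $\chi'(S)=0$ and
\[
|D\Psi[k(\cdot,b')]|=|k(b_0,b')+k(b_1,b')|\le|I|.
\]
\item Suppose $b'\notin I$. Then $k(\cdot,b')$ is $1$-Lipschitz on $I$, and the first term of \eqref{split} has total mass zero. So
\[
|D\Psi[k(\cdot,b')]|\le2|I|+2\cdot\mathbf 1_{\{Y^n(a)\le3\delta\}}.
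\]
\item The remaining part comes from $cU$ with $b'\in I$. It contributes at most $C|I|\,\|U\|_\infty$.
\end{itemize}
With $\Xi_n=\eta^n(O)+\|U\|_\infty$, the last term of \eqref{LZ} is therefore at most
\[
C|I|\,\Xi_n+C\big(\kappa_n+\|U\|_\infty\sigma_n\big).
\]

Next split $\NN=\NN_1+\NN_2$ according to \eqref{split}. Since $2(1-e^{-|b-b'|/2})\le|b-b'|$, we have $\langle\NN_1\rangle\le4|Q|$. On $\Omega_\delta$ we have $\langle\NN_2\rangle\le4\sigma_n$. The same bounds hold for $\hat\NN$.

\Step{3} We let $n\to\infty$ along the subsequence which defines $u$, and then $\delta\to0$. In a Skorokhod representation, $Y^n\to Y\ge0$ uniformly, and
\[
\limsup_n\sigma_n\le\operatorname{Leb}\{Y\le4\delta\},\qquad\limsup_n\kappa_n\le\eta\big(\{b'\notin(b_0,b_1),\ Y(a)\le4\delta\}\big).
\]
Both bounds tend to $0$ with $\delta$, by Lemma \ref{sparse}. By \eqref{tail}, $\NN_2$ and $\hat\NN_2$ also tend to $0$ in probability in this double limit. Apply \eqref{tail} to $\NN_1$ and $\hat\NN_1$. With $\Xi=\eta(O)+\|u\|_\infty$, we obtain for all $\lambda>0$
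\begin{equation}\label{Htail}
\PP\Big(\big|H_I(u(a_1,\cdot))-H_I(u(a_0,\cdot))\big|>\lambda+C|I|\,\Xi\Big)\le Ce^{-\lambda^2/(C|Q|)}.
\end{equation}
The constant $C$ does not depend on $Q$.

\Step{4} Let $\rho$ be dyadic. There are at most $C\rho^{-8}$ rectangles with corners in $\rho^2\Z^2\cap O$. Apply \eqref{Htail} with $\lambda=\rho^{3/4}$ to those with $d(Q)\le2\rho$. By the Borel-Cantelli lemma, almost surely the increments of $H_I$ across all these rectangles are at most $C_\omega\rho^{3/4}$, for all $\rho$. A general rectangle with $\rho/2<d(Q)\le\rho$ is within distance $\rho^2$ of one of them. By (e), this changes the increment by at most $C_\omega\rho^{9/10}$. Hence (d) holds.
\end{proof}

This completes the proof of Theorem \ref{stat}, and therefore of Theorem \ref{main}.

\subsection{Mean of the reflection measure}
\begin{Th}\label{mass}
For the solution of Theorem \ref{main}, the measure $\E[\eta]$ has constant density $2m^{3/2}/\sqrt\pi$. In particular the reflection measure does not vanish.
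\end{Th}
\begin{proof}
By Theorem \ref{main} iii), $\E[u(z)]=\E[R(0)]=2/\sqrt{\pi m}$ for all $z$. The rectangular increment of $e^{t/2}$ over $Q$ is $\frac14\int_Qe^{t/2}$. Taking expectations in \eqref{rect}, we get
\[
\E[\zeta(Q)]=\big(\tfrac14-c\big)\,\E[R(0)]\int_Qe^{t/2}=m^2\,\E[R(0)]\int_Qe^{t/2}.
\]
Since $\zeta=e^{t/2}\eta$, the result follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AP} L. Amerio and G. Prouse. Study of the motion of a string vibrating against an obstacle. \emph{Rend. Mat.} (6) 8 (1975).
\bibitem{B} P. Ballard. The dynamics of discrete mechanical systems with perfect unilateral constraints. \emph{Arch. Ration. Mech. Anal.} 154 (2000).
\bibitem{BS} A. Bamberger and M. Schatzman. New results on the vibrating string with a continuous obstacle. \emph{SIAM J. Math. Anal.} 14 (1983).
\bibitem{BBO} P. Biane, P. Bougerol and N. O'Connell. Littelmann paths and Brownian paths. \emph{Duke Math. J.} 130 (2005).
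\bibitem{DMZ} R. C. Dalang, C. Mueller and L. Zambotti. Hitting properties of parabolic s.p.d.e.'s with reflection. \emph{Ann. Probab.} 34 (2006).
\bibitem{D} A. M. Davie. Differential equations driven by rough paths: an approach via discrete approximation. \emph{Appl. Math. Res. Express} (2008).
\bibitem{DZ} A. Debussche and L. Zambotti. Conservative stochastic Cahn-Hilliard equation with reflection. \emph{Ann. Probab.} 35 (2007).
\bibitem{F} L. Friedlander. An invariant measure for the equation $u_{tt}-u_{xx}+u^3=0$. \emph{Comm. Math. Phys.} 98 (1985).
\bibitem{G} L. Gouden\`ege. Stochastic Cahn-Hilliard equation with singular nonlinearity and reflection. \emph{Stochastic Process. Appl.} 119 (2009). arXiv:0811.0580.
\bibitem{GK} I. Gy\"ongy and N. Krylov. Existence of strong solutions for It\^o's stochastic equations via approximations. \emph{Probab. Theory Related Fields} 105 (1996).
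\bibitem{K} J. U. Kim. On a stochastic wave equation with unilateral boundary conditions. \emph{Trans. Amer. Math. Soc.} 360 (2008).
\bibitem{LLZ} C. Labb\'e, T. Le Guerch and L. Zambotti. From skew to reflected SPDEs. arXiv:2609.13014.
\bibitem{LiLiZ} Q. Li, Y. Li and T. Zhang. Reflected stochastic partial differential equations with fully local monotone coefficients in infinite dimensional domains. arXiv:2603.04104.
\bibitem{LM} K. Lin and C. Mueller. Can the stochastic wave equation with strong drift hit zero? \emph{Electron. J. Probab.} 24 (2019).
\bibitem{LZ} T. J. Lyons and W. Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. \emph{Ast\'erisque} 157--158 (1988).
\bibitem{MV} H. P. McKean and K. L. Vaninsky. Statistical mechanics of nonlinear wave equations. In \emph{Trends and Perspectives in Applied Mathematics}. Springer, 1994.
\bibitem{NP} D. Nualart and \'E. Pardoux. White noise driven quasilinear SPDEs with reflection. \emph{Probab. Theory Related Fields} 93 (1992).
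\bibitem{OP} S. Orey and W. E. Pruitt. Sample functions of the $N$-parameter Wiener process. \emph{Ann. Probab.} 1 (1973).
\bibitem{P} J. W. Pitman. One-dimensional Brownian motion and the three-dimensional Bessel process. \emph{Adv. in Appl. Probab.} 7 (1975).
\bibitem{RY} D. Revuz and M. Yor. \emph{Continuous Martingales and Brownian Motion}. Third edition, Springer, 1999.
\bibitem{S} M. Schatzman. A hyperbolic problem of second order with unilateral constraints: the vibrating string with a concave obstacle. \emph{J. Math. Anal. Appl.} 73 (1980).
\bibitem{Z} L. Zambotti. A reflected stochastic heat equation as symmetric dynamics with respect to the 3-d Bessel bridge. \emph{J. Funct. Anal.} 180 (2001).
\end{thebibliography}
\end{document}
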